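\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\SN}{{\mathbb S}^{N-1}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\PP}{{\mathcal P}}
\DeclareMathOperator{\dive}{div}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newenvironment{pf}{\noindent{\sc Proof}.\enspace}{\hfill\qed\medskip}
\newenvironment{pfn}[1]{\noindent{\bf Proof of {#1}.\enspace}}{\hfill\qed\medskip}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}

\begin{document}

\title[Ratios of solutions to elliptic equations]{Sharp regularity of ratios of solutions to elliptic equations via monotonicity methods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent By an Almgren type monotonicity formula and a blow-up analysis, we prove the higher order boundary Harnack principle across singular nodal sets in every dimension: if one solution of an elliptic equation with $C^{k,\alpha}$ coefficients, $k\geq1$, vanishes wherever another nontrivial one does, their ratio is of class $C^{k+1,\alpha}$. For smooth coefficients, a nontrivial solution divides every smooth function vanishing on its nodal set.
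\end{abstract}

\maketitle

\section{Introduction and main results}

The ratio of two solutions to an elliptic equation which vanish on a common set has been studied both when that set is the boundary of a domain and when it is an interior nodal set. For positive solutions, the boundary Harnack principle makes the ratio H\"older continuous near a rough boundary and as regular as the solutions near a smooth one, see \cite{JK,DS}. Nodal sets are harder to treat, because they have singular points near which their shape may change from one scale to the next, see \cite{Fi,LL,LM1,LM2,Man,TTV1,TTV2}.

We consider operators with real coefficients
\begin{equation}\label{op}
\LL u=\dive(A\nabla u)+b\cdot\nabla u+cu
\end{equation}
in an open subset of $\R^N$, $N\geq2$, and real weak solutions $u\not\equiv0$ and $v$ such that
\begin{equation}\label{incl}
Z(u)\subset Z(v),\qquad\text{where } Z(u)=\{x:u(x)=0\}.
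\end{equation}
For planar harmonic functions with the same zeros, Mangoubi \cite{Man} estimated the gradient of $\log|v/u|$. Logunov and Malinnikova \cite{LM1,LM2} proved, in every dimension, that the ratio of harmonic functions with the same zeros is real analytic and satisfies Harnack and derivative estimates. Their method divides one Taylor series by another, and so it requires analytic coefficients.

For Lipschitz $A$, F.~Lin and Z.~Lin \cite{LL} proved that $v/u$ is H\"older continuous. Terracini, Tortone and Vita \cite{TTV1} showed that $A\in C^{k,\alpha}$ implies $v/u\in C^{k+1,\alpha}$ near the regular part of $Z(u)$, where $\nabla u\neq0$. Across the singular part, for Lipschitz $A$ and under a bound on the frequency of $u$, they obtained $C^{0,\alpha}$ estimates for all $\alpha<1$ in any dimension, and $C^{1,\alpha}$ estimates for $N=2$, see \cite{TTV1,TTV2}. Fioravanti \cite{Fi} recently studied nodal sets with a product structure built from two-dimensional ones. This leaves the following question: does the higher order boundary Harnack principle hold across an arbitrary singular nodal set? For $N\geq3$, to the best of our knowledge, even the Lipschitz continuity of $v/u$ for $C^\infty$ coefficients was unknown.

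We combine monotonicity and blow-up, as in the work of Felli, Ferrero and Terracini \cite{FFT} on a different problem, the asymptotics of solutions at a singularity of an electromagnetic potential. They use the monotonicity formula of Almgren \cite{Al} and Garofalo and Lin \cite{GL1,GL2} to show that a solution, divided by its own height, has nontrivial blow-up limits. They then exclude a degenerate rate by using the classification of these limits at radii where a normalized height is maximal, see \cite[Lemma 2.11]{FFT}. We make a similar choice of radii, with moving centers, for the distance between $v$ and the polynomial multiples of $u$. Our aims are:
\begin{itemize}
\item[-] to answer the question above affirmatively, in every dimension and at every order, with optimal exponents and uniform estimates,
\item[-] to allow $u$ and $v$ to solve different equations,
\item[-] to extend the division by $u$ to functions which solve no equation, and to distributions.
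\end{itemize}

We write $B_r(x)$ for the open ball, $B_r=B_r(0)$, and $\|z\|_E=\sup_E|z|$. Fix an integer $k\geq0$, $\alpha\in(0,1)$ and $\Lambda,K\geq1$. The assumptions on the operator, in $B_3$, are
\begin{align}
&A=A^T,\qquad \Lambda^{-1}I\leq A\leq\Lambda I,
&&\text{\bf (ellipticity)}\tag{\bf A.1}\\[3pt]
&\|A\|_{C^{k,\alpha}}+\|b\|_{C^{k-1,\alpha}}+\|c\|_{C^{k-1,\alpha}}\leq\Lambda,
&&\text{\bf (regularity)}\tag{\bf A.2}
\end{align}
where $C^{-1,\alpha}$ stands for $L^\infty$. The assumption on the denominator is
\begin{align}
&0<\|u\|_{B_{2r}(x)}\leq K\|u\|_{B_r(x)}\quad\text{for }x\in B_1,\ 0<r\leq1.
&&\text{\bf (doubling)}\tag{\bf A.3}
\end{align}
By the last part of the following theorem, {\bf (A.3)} is a restriction only when $A$ is not Lipschitz.

\begin{Theorem}\label{t:ratio}
Let $\LL_1,\LL_2$ be operators of the form \eqref{op}, with coefficients $A_i,b_i,c_i$ satisfying {\bf (A.1)}, {\bf (A.2)}. Let $u,v$ be bounded weak solutions to $\LL_1u=0$, $\LL_2v=0$ in $B_3$ such that \eqref{incl} and {\bf (A.3)} hold. Set
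\[
m=\begin{cases}k+1,&\text{if }A_1=A_2\text{ and }b_1=b_2,\\ k,&\text{otherwise.}\end{cases}
\]
Then there is a unique $w\in C^{m,\alpha}(B_1)$ such that $v=wu$ in $B_1$, and
\begin{equation}\label{main}
\|w\|_{C^{m,\alpha}(B_1)}\leq C\,\frac{\|v\|_{B_3}}{\|u\|_{B_1}},\qquad C=C(N,k,\alpha,\Lambda,K).
\end{equation}
Moreover, if $A_1$ is Lipschitz, in particular if $k\geq1$, then every bounded solution $u\not\equiv0$ satisfies {\bf (A.3)}, with $K$ depending only on $N$, $\Lambda$, and upper bounds for $\|\nabla A_1\|_{L^\infty}$ and $\|u\|_{B_3}/\|u\|_{B_1}$.
\end{Theorem}

Both exponents are optimal. To see this, write $x=(x',x_N)$ and let
\[
g(t)=\int_0^t(1+|\tau|^{k+\alpha})\,d\tau,\qquad \LL=\Delta_{x'}+\partial_N\Big(\frac1{g'(x_N)}\,\partial_N\Big).
\]
For any harmonic polynomial $P(x')\not\equiv0$, the functions $P(x')$ and $P(x')g(x_N)$ are annihilated by $\LL$, and their ratio is not $C^{k+1,\beta}$ for any $\beta>\alpha$. The ratio of $g(x_N)$ to the harmonic function $x_N$ is not $C^{k,\beta}$ for any $\beta>\alpha$.

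The potentials $c_1,c_2$ may differ in both cases, so eigenfunctions with different eigenvalues are covered with $m=k+1$. For a single equation we obtain the following statement.

\begin{Corollary}\label{c:ratio}
Let $\Omega\subset\R^N$ be open and connected, let $A$ be locally Lipschitz and satisfy {\bf (A.1)}, and let $b,c\in L^\infty_{\rm loc}(\Omega)$. If $\LL u=\LL v=0$ in $\Omega$, $u\not\equiv0$, and \eqref{incl} holds, then $v/u$ extends to a function $w\in C^{1,\alpha}_{\rm loc}(\Omega)$ for every $\alpha\in(0,1)$. If the coefficients are smooth, so is $w$. If $Z(u)=Z(v)$, then $w$ has no zeros.
\end{Corollary}

The main obstacle in the proof is that, for a polynomial $q$, the second order equation for the remainder $v-qu$ contains the term $A\nabla q\cdot\nabla u$. A priori this term is much larger than the remainder, so the equation does not pass to the blow-up limit. We use an equation of order $2m+4$ instead. The product of a polynomial and a harmonic function is polyharmonic, and Lemma \ref{l:comm} gives a form of this classical fact for variable coefficients. It forces the limit of the remainders to be a polynomial, which can then be divided algebraically. No information on the geometry of nodal domains is needed. Blow-up proofs of Schauder estimates go back to Simon \cite{Si}, and our treatment of the approximating polynomials follows Campanato \cite{Ca} and Serra \cite{Se}.

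If the numerator solves no equation, the same method applies with a loss of derivatives.

\begin{Theorem}\label{t:div}
Let $\LL$ have coefficients in $C^\infty(\overline{B_3})$ and satisfy {\bf (A.1)}, and let $u\in C^\infty(\overline{B_3})$, $u\not\equiv0$, solve $\LL u=0$. Then the largest vanishing order $d\geq 0$ of $u$ on $\overline{B_1}$ is finite. For every integer $m\geq0$ and $\alpha\in(0,1)$, every $f\in C^{m+d,\alpha}(B_3)$ vanishing on $Z(u)$ can be written as $f=wu$ in $B_1$, with
\[
\|w\|_{C^{m,\alpha}(B_1)}\leq C\|f\|_{C^{m+d,\alpha}(B_3)}
\]
and $C$ independent of $f$.
\end{Theorem}

The loss of $d$ derivatives cannot be reduced: take $u$ harmonic and homogeneous of degree $d$, and $f=|x|^{m+\alpha}u$. Theorem \ref{t:div} yields a Nullstellensatz for nodal sets, valid for instance for the eigenfunctions of any smooth Riemannian metric.

\begin{Corollary}\label{c:div}
Let $u\not\equiv0$ be a real solution of a homogeneous linear second order elliptic equation with smooth real coefficients on a connected manifold $M$ without boundary, $\dim M\geq2$. Then
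\begin{itemize}
\item[\rm (i)] $\{f\in C^\infty(M):f=0\text{ on }Z(u)\}=u\,C^\infty(M)$;
\item[\rm (ii)] for every distribution $T$ on $M$ there is a distribution $S$ with $uS=T$.
\end{itemize}
\end{Corollary}

The division of distributions by polynomials and by analytic functions is due to H\"ormander \cite{Ho} and \L ojasiewicz \cite{Lo}, see also \cite{Mal}. In Corollary \ref{c:div} the equation takes the place of analyticity. Finite vanishing order alone would not be enough: $x_2^2+e^{-2/x_1^2}$ does not divide $e^{-1/x_1^2}$, although the latter is flat at the only zero of the former.

\section{Proof of Theorem \ref{t:ratio}}

Under {\bf (A.1)}, {\bf (A.2)}, weak solutions of $\LL z=g$ in $B_{2r}(x)\subset B_3$, with $g$ bounded, are locally $C^{1,\alpha}$ and satisfy
\begin{equation}\label{grad}
r\|\nabla z\|_{B_r(x)}+r^{1+\alpha}[\nabla z]_{C^{0,\alpha}(B_r(x))}\leq C\big(\|z\|_{B_{2r}(x)}+r^2\|g\|_{L^\infty(B_{2r}(x))}\big),
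\end{equation}
see \cite[Section 8.11]{GT}.

We begin with the monotonicity formula and the doubling property. Both are known \cite{GL1,GL2}, and we include proofs of the versions we need. If $A(0)=I$, let $\mu(x)=A(x)x\cdot x/|x|^2$, $\nu=x/|x|$, and
\[
H(r)=r^{1-N}\int_{\partial B_r}\mu u^2\,dS,\qquad
D(r)=r^{2-N}\int_{\partial B_r}u\,A\nabla u\cdot\nu\,dS,\qquad
\NN(r)=\frac{D(r)}{H(r)}.
\]

\begin{Lemma}\label{l:mono}
Let $\LL u=0$ in $B_\rho$, where {\bf (A.1)} holds, $A(0)=I$, $A$ is Lipschitz, and $|\nabla A|+|b|+|c|\leq\Lambda$. There are $r_0\in(0,\rho)$ and $C$, depending only on $N,\Lambda,\rho$, such that on $(0,r_0]$
\begin{equation}\label{Hprime}
\Big|H'-\frac2rD\Big|\leq CH\quad\text{a.e.},\qquad e^{Cr}H(r)\text{ is nondecreasing}.
\end{equation}
Unless $u\equiv0$ in $B_{r_0}$, we have $H>0$ on $(0,r_0]$, and $e^{Cr}(\NN(r)+1)$ is positive and nondecreasing there.
\end{Lemma}

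\begin{pf}
Put $f=b\cdot\nabla u+cu$ and
\[
E(r)=r^{2-N}\int_{B_r}A\nabla u\cdot\nabla u\,dx,\qquad
J(r)=r^{3-N}\int_{\partial B_r}\mu^{-1}(A\nabla u\cdot\nu)^2\,dS .
\]
The Poincar\'e inequality with boundary term gives $r^{-N}\int_{B_r}u^2\leq C(E+H)$. Since $D=E-r^{2-N}\int_{B_r}uf$, it follows that $|D-E|\leq Cr(E+H)$. Thus, for $r_0$ small,
\begin{equation}\label{coerc}
D\geq-CrH,\qquad D+H\geq\tfrac12(E+H).
\end{equation}
Differentiating $r^NH=\int_{B_r}\dive(u^2Ax)\,dx$ and using $\mu=1+O(r)$, $\dive(Ax)=N+O(r)$, we get the first part of \eqref{Hprime}. The second part follows from \eqref{coerc}.

The field $X=Ax/\mu$ is Lipschitz, $\nabla X=I+O(|x|)$, and $X\cdot\nu=|x|$. As $u\in H^2_{\rm loc}$, we may integrate the divergence of $(A\nabla u\cdot\nabla u)X-2(X\cdot\nabla u)A\nabla u$ over $B_r$. This gives the Pohozaev type identity
\[
r^{3-N}\int_{\partial B_r}A\nabla u\cdot\nabla u\,dS=(N-2)E+2J+O\big(r(E+H)\big).
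\]
Hence $rE'=2J+O(r(E+H))$ and $r^{3-N}\int_{\partial B_r}|uf|\,dS\leq Cr(\sqrt{HJ}+E+H)$. Therefore
\[
rD'\geq2J-Cr\big(\sqrt{HJ}+E+H\big).
\]
Where $H>0$, let $\sigma=\sqrt{J/H}$. Then $\sigma\geq|\NN|$ by Schwarz's inequality, $\NN\geq-\frac12$ by \eqref{coerc}, and
\begin{align*}
r\NN'&\geq2(\sigma^2-\NN^2)-Cr(\sigma+\NN+1)\\
&\geq2(\sigma-|\NN|)^2-Cr(\sigma-|\NN|)-C'r(\NN+1)\geq-C''r(\NN+1).
\end{align*}
This is the asserted monotonicity on the set $\{H>0\}$. If $u\not\equiv0$ in $B_{r_0}$, that set is an interval $(r_*,r_0]$ by \eqref{Hprime}, and $\NN$ is bounded on it. If $r_*>0$, then $(\log H)'$ is bounded on $(r_*,r_0)$, which contradicts $H(r_*)=0$.
\end{pf}

\begin{Lemma}\label{l:doub}
Let {\bf (A.1)} hold in $B_3$, with $A$ Lipschitz and $|\nabla A|+|b|+|c|\leq\Lambda$. A solution $u\not\equiv0$ of $\LL u=0$ vanishes identically on no ball. If $u$ is bounded and $\|u\|_{B_3}\leq M_0\|u\|_{B_1}$, then {\bf (A.3)} holds with $K=K(N,\Lambda,M_0)$.
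\end{Lemma}

\begin{pf}
We apply Lemma \ref{l:mono} to $y\mapsto u(x+A(x)^{1/2}y)$ and denote the corresponding functions by $H_x,\NN_x$. The radius $r_0$ can be chosen locally uniformly in $x\in B_3$. Hence the interior of $Z(u)$ is closed in $B_3$, which proves the first claim.

Let $\|u\|_{B_3}=1$. For each $\rho\in(0,1]$ we claim that
\begin{equation}\label{lower}
\|u\|_{B_\rho(x)}\geq\delta(N,\Lambda,M_0,\rho)>0\qquad\text{for all }x\in B_1.
\end{equation}
Otherwise we take a sequence of counterexamples. Along a subsequence the centers converge, the solutions converge in $C^1_{\rm loc}(B_3)$ by \eqref{grad}, the matrices converge uniformly, and the lower order coefficients converge weakly$^*$ in $L^\infty$. The limit solves an equation of the same class, vanishes on a ball, and has supremum at least $1/M_0$ in $B_1$. This contradicts the first claim.

Let $\lambda=2\sqrt\Lambda$ and take $r_0\leq1/\lambda$ valid for all $x\in B_1$. The local $L^2$--$L^\infty$ estimate and the monotonicity of $e^{Cr}H_x$ give
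\[
C^{-1}\|u\|^2_{B_{r/\lambda}(x)}\leq H_x(r)\leq C\|u\|^2_{B_{\lambda r}(x)},\qquad r\leq r_0.
\]
By \eqref{lower}, $H_x(r_0)\leq CH_x(r_0/2)$. By \eqref{Hprime}, $\NN_x\leq C$ at some point of $(r_0/2,r_0)$, and so $\NN_x\leq C$ on $(0,r_0/2]$ by monotonicity. Integrating \eqref{Hprime}, we find for $r\leq r_0/(4\lambda)$
\[
\|u\|^2_{B_{2r}(x)}\leq CH_x(2\lambda r)\leq CH_x(r/\lambda)\leq C\|u\|^2_{B_r(x)}.
\]
For larger $r$, {\bf (A.3)} follows from \eqref{lower}.
\end{pf}

The next lemma will be applied to blow-up limits. It goes back to Brelot and Choquet \cite{BC} and Murdoch \cite{Mu}, and it is also the algebraic basis of \cite{LM1}.

\begin{Lemma}\label{l:alg}
Let $A$ be a constant positive definite symmetric matrix and let $P\not\equiv0$ be a real polynomial with $\dive(A\nabla P)=0$. Then $P$ divides every real polynomial vanishing on $Z(P)$.
\end{Lemma}

\begin{pf}
After a linear change of variables $P$ is harmonic. Suppose that $P=fg$ with $f\geq0$ nonconstant. The homogeneous parts of top degree satisfy $P^*=f^*g^*$ and $f^*\geq0$. Since $P^*$ is harmonic, it is orthogonal on $\SN$ to all polynomials of lower degree. Thus $\int_{\SN}f^*(g^*)^2\,dS=0$, which is impossible.

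Hence every nonconstant factor of $P$ changes sign, and in particular $P$ has no repeated factor. An irreducible real polynomial which changes sign divides every polynomial vanishing on its real zero set \cite[Theorem 4.5.1]{BCR}. We conclude by applying this to each irreducible factor of $P$.
\end{pf}

In the next three lemmas $m\geq0$ is an arbitrary integer, $s=m+\alpha$, and $\PP_m$ is the space of polynomials of degree at most $m$. The function $u$ solves $\LL u=0$, {\bf (A.1)}--{\bf (A.3)} hold, and $\|u\|_{B_1}=1$. The function $v$ is only assumed to be bounded and continuous in $B_3$. Constants depend on $N,k,m,\alpha,\Lambda,K$.

For $x\in B_1$ we define the height $h(x,r)=\|u\|_{B_r(x)}$. Let $\kappa=\log_2K$. Since $B_1\subset B_2(x)$, iteration of {\bf (A.3)} gives, for $r\in(0,1]$,
\begin{equation}\label{height}
h(x,r)\geq K^{-2}r^\kappa,\qquad h(x,Rr)\leq KR^\kappa h(x,r)\quad\text{if }1\leq R\leq1/r.
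\end{equation}
The distance from $v$ to the polynomial multiples of $u$ is measured by
\[
e(x,r)=\frac1{h(x,r)}\min_{q\in\PP_m}\|v-qu\|_{B_r(x)},\qquad x\in B_1,\ 0<r\leq1,
\]
and $q_{x,r}$ denotes a minimizer. We will repeatedly use that, for $q\in\PP_m$ and $t\geq1$,
\begin{equation}\label{poly}
\|q\|_{B_{tr}(x)}\leq Ct^m\|q\|_{B_r(x)},\qquad|\partial^\beta q(x)|\leq Cr^{-|\beta|}\|q\|_{B_r(x)}.
\end{equation}

\begin{Lemma}\label{l:poly}
Let $x,y\in B_1$ and $0<\rho\leq r\leq1$. Then
\begin{itemize}
\item[\rm (i)] $\|q_{x,r}\|_{B_r(x)}\leq Cr^{-\kappa}\|v\|_{B_3}$;
\item[\rm (ii)] if $B_\rho(y)\subset B_r(x)$ and $\rho\geq r/2$, then
\[
\|q_{x,r}-q_{y,\rho}\|_{B_r(x)}\leq C\big(e(x,r)+e(y,\rho)\big);
\]
\item[\rm (iii)] if $e(x,t)\leq\Theta t^s$ for all $t\in[\rho,r]$, then
\[
\|q_{x,r}-q_{x,\rho}\|_{B_r(x)}\leq C\Theta r^s,\qquad\|q_{x,r}-q_{x,\rho}\|_{B_3}\leq C\Theta r^\alpha.
\]
\end{itemize}
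\end{Lemma}

\begin{pf}
By \eqref{grad} and {\bf (A.3)}, $|\nabla u|\leq Ch(x,r)/r$ in $B_r(x)$. So $B_r(x)$ contains a ball of radius $r/C$ on which $|u|\geq h(x,r)/2$. By \eqref{poly},
\begin{equation}\label{equiv}
h(x,r)\|q\|_{B_r(x)}\leq C\|qu\|_{B_r(x)}\qquad\text{for all }q\in\PP_m.
\end{equation}
Since $\|q_{x,r}u\|_{B_r(x)}\leq2\|v\|_{B_3}$, (i) follows from \eqref{equiv} and \eqref{height}.

In (ii) we have $h(x,r)\leq h(y,2r)\leq K^2h(y,\rho)$. Hence
\[
\|(q_{x,r}-q_{y,\rho})u\|_{B_\rho(y)}\leq K^2\big(e(x,r)+e(y,\rho)\big)h(y,\rho),
\]
and we apply \eqref{equiv} in $B_\rho(y)$ and then \eqref{poly}.

For (iii), let $t_j=\max\{2^{-j}r,\rho\}$. By (ii) and \eqref{poly},
\[
\|q_{x,t_j}-q_{x,t_{j+1}}\|_{B_r(x)}\leq C2^{jm}\Theta(2^{-j}r)^s=C\Theta r^s2^{-j\alpha}.
\]
Summation over $j$ gives the first estimate, and \eqref{poly} then gives the second.
\end{pf}

\noindent Decay of $e$ implies the existence and the regularity of the quotient.

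\begin{Lemma}\label{l:camp}
Assume that $\|v\|_{B_3}\leq\Theta$ and $e(x,r)\leq\Theta r^s$ for all $x\in B_1$, $r\in(0,1]$. Then there is a unique continuous $w$ with $v=wu$ in $B_1$, and $\|w\|_{C^{m,\alpha}(B_1)}\leq C\Theta$.
\end{Lemma}

\begin{pf}
By Lemma \ref{l:poly} (i) and (iii), $q_{x,r}$ converges as $r\to0^+$ to some $q_x\in\PP_m$, and
\[
\|q_x\|_{B_3}\leq C\Theta,\qquad\|q_x-q_{x,r}\|_{B_r(x)}\leq C\Theta r^s.
\]
Let $x,y\in B_1$ with $0<\rho=|x-y|\leq\frac12$. Lemma \ref{l:poly} (ii) with $r=2\rho$ yields $\|q_x-q_y\|_{B_\rho(y)}\leq C\Theta\rho^s$. Setting $w_\beta(x)=(\partial^\beta q_x)(x)$, we obtain from \eqref{poly}
\[
|w_\beta(y)-(\partial^\beta q_x)(y)|\leq C\Theta|x-y|^{s-|\beta|},\qquad|\beta|\leq m.
\]
For $|\beta|<m$ this shows that $w_\beta$ is differentiable, with $\partial_iw_\beta(x)=(\partial_i\partial^\beta q_x)(x)$. For $|\beta|=m$ it is a H\"older estimate for $w_\beta$. Since $|w_\beta|\leq C\Theta$, the function $w=w_0$ satisfies $\|w\|_{C^{m,\alpha}(B_1)}\leq C\Theta$.

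Letting $r\to0^+$ in $|v(x)-q_{x,r}(x)u(x)|\leq\Theta r^sh(x,r)$ gives $v=wu$. Uniqueness holds because $\{u\neq0\}$ is dense in $B_1$ by \eqref{height}.
\end{pf}

\noindent If the decay fails, we blow up at a scale where $r^{-s}e$ is almost maximal.

\begin{Lemma}\label{l:blowup}
Let $(u_n,v_n)$ be pairs as above, with operators depending on $n$ and with $\Lambda,K$ fixed. Assume that $\|v_n\|_{B_3}\leq1$, $Z(u_n)\subset Z(v_n)$, and $\sup_{x,r}r^{-s}e_n(x,r)>n$. Then there exist $\theta_n\to+\infty$, $x_n\in B_1$, $r_n\to0^+$, and $q_n\in\PP_m$ with $\|q_n\|_{B_3}\to0$, such that the functions
\[
U_n(y)=\frac{u_n(x_n+r_ny)}{h_n(x_n,r_n)},\qquad
Y_n(y)=\frac{(\theta_n^{-1}v_n-q_nu_n)(x_n+r_ny)}{r_n^s\,h_n(x_n,r_n)}
\]
have the following properties:
\begin{itemize}
\item[\rm (i)] $\|U_n\|_{B_R}\leq KR^\kappa$ and $\|Y_n\|_{B_R}\leq CR^s\|U_n\|_{B_R}$ for $1\leq R\leq1/r_n$;
\item[\rm (ii)] no subsequence of $Y_n$ converges locally uniformly in $\R^N$ to a polynomial.
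\end{itemize}
\end{Lemma}

\begin{pf}
Choose $\rho_n>0$ such that
\[
\theta_n:=\sup\{r^{-s}e_n(x,r):x\in B_1,\ \rho_n\leq r\leq1\}>n.
\]
This number is finite because $e_n(x,r)\leq K^2r^{-\kappa}$. Pick $x_n\in B_1$ and $r_n\in[\rho_n,1]$ with $r_n^{-s}e_n(x_n,r_n)\geq\theta_n/2$. The same bound on $e_n$ shows that $r_n\to0$.

From now on $e_n$ and the minimizers refer to $\theta_n^{-1}v_n$, whose supremum is at most $1/n$. Thus
\begin{equation}\label{extremal}
e_n(x_n,r_n)\geq\tfrac12r_n^s,\qquad e_n(x_n,r)\leq r^s\quad\text{for }r_n\leq r\leq1.
\end{equation}
Let $q_n=q_{x_n,r_n}$. For fixed $\rho\in(0,1)$ and large $n$, Lemma \ref{l:poly} gives
\[
\|q_n\|_{B_3}\leq\|q_n-q_{x_n,\rho}\|_{B_3}+\|q_{x_n,\rho}\|_{B_3}\leq C\rho^\alpha+C\rho^{-m-\kappa}n^{-1}.
\]
Hence $\|q_n\|_{B_3}\to0$. The first bound in (i) is \eqref{height}. The second follows from \eqref{extremal} with $r=Rr_n$, together with the estimate $\|q_{x_n,Rr_n}-q_n\|_{B_{Rr_n}(x_n)}\leq C(Rr_n)^s$ of Lemma \ref{l:poly} (iii).

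To prove (ii), suppose that $Y_n$ converges along a subsequence to a polynomial $Y$. By (i) and \eqref{grad}, along a further subsequence $U_n\to P$ in $C^1_{\rm loc}(\R^N)$, where $\|P\|_{B_1}=1$ and $\dive(A^\infty\nabla P)=0$ for a constant positive definite symmetric matrix $A^\infty$. By (i) and Liouville's theorem, $P$ is a polynomial.

If $P(y)=0$, then $P$ takes both signs in every ball centered at $y$, by the strong maximum principle. So there are points $y_n\to y$ with $U_n(y_n)=0$. The inclusion of the nodal sets gives $Y_n(y_n)=0$, and hence $Y(y)=0$. By Lemma \ref{l:alg}, $Y=pP$ for a polynomial $p$. By (i), $\|Y\|_{B_R}\leq CR^s\|P\|_{B_R}$ for all $R\geq1$. Therefore $\deg p\leq s$, that is, $p\in\PP_m$.

We can then use $q_n+r_n^s\,p((\cdot-x_n)/r_n)$ as a competitor in the definition of $e_n(x_n,r_n)$. This gives
\[
\tfrac12\leq r_n^{-s}e_n(x_n,r_n)\leq\|Y_n-pU_n\|_{B_1}\to0,
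\]
a contradiction.
\end{pf}

To contradict Lemma \ref{l:blowup} (ii) we need an equation for the limit of $Y_n$. It comes from the following identity, in which an operator of order $2j+2$ acts on solutions as one of order $j+2$.

\begin{Lemma}\label{l:comm}
Let $\TT_1,\TT_2$ be scalar second order differential operators with smooth coefficients, let $q$ be smooth, and let $j\geq0$. There are smooth functions $p_\beta$, $|\beta|\leq j+2$, such that
\[
\TT_1^{\,j}\TT_2(qz)=\sum_{|\beta|\leq j+2}p_\beta\,\partial^\beta z
\]
for every smooth local solution of $\TT_1z=0$. Each $p_\beta$ is a universal polynomial in $q$, the coefficients of $\TT_1,\TT_2$, and their derivatives.
\end{Lemma}

\begin{pf}
Define ${\mathcal B}_0z=\TT_2(qz)$ and ${\mathcal B}_{i+1}=\TT_1{\mathcal B}_i-{\mathcal B}_i\TT_1$. The commutator of scalar operators of orders $2$ and $\ell$ has order at most $\ell+1$, so ${\mathcal B}_j$ has order at most $j+2$. If $\TT_1z=0$, then $\TT_1{\mathcal B}_iz={\mathcal B}_{i+1}z$ for every $i$. Hence $\TT_1^{\,j}{\mathcal B}_0z={\mathcal B}_jz$.
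\end{pf}

\begin{pfn}{Theorem \ref{t:ratio}}
The last assertion is Lemma \ref{l:doub}. For the rest, normalize $\|u\|_{B_1}=1$ and $\|v\|_{B_3}\leq1$. By Lemma \ref{l:camp}, it suffices to prove $e(x,r)\leq Cr^s$ with $C=C(N,k,\alpha,\Lambda,K)$.

Fix one of the two cases in the definition of $m$, and suppose that no such constant exists. Then there are operators and pairs of solutions $(u_n,v_n)$ to which Lemma \ref{l:blowup} applies. We shall show that a subsequence of $Y_n$ converges to a polynomial. We mostly omit the index $n$, so that $r=r_n$, $U=U_n$, $Y=Y_n$. We fix $R\geq1$. The symbols $O,o$ refer to $n\to+\infty$ and may depend on $R$.

\smallskip\noindent
{\bf Step 1: replacement by solutions of smooth equations.} Set
\[
Q(y)=q_n(x_n+ry),\qquad V=r^sY+QU.
\]
Then $V$ is a constant multiple of $v_n(x_n+r\,\cdot)$. Hence $L_1U=0$ and $L_2V=0$, where
\[
L_iz=\dive\big(A_i(x_n+ry)\nabla z\big)+r\,b_i(x_n+ry)\cdot\nabla z+r^2c_i(x_n+ry)z.
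\]
Let $\TT_i$ be obtained from $\LL_i$ by replacing $A_i$ with its Taylor polynomial of degree $k$ at $x_n$, and $b_i,c_i$ with their Taylor polynomials of degree $k-1$ (with $0$ if $k=0$). Let $T_i$ be obtained from $\TT_i$ by the rescaling which produced $L_i$ from $\LL_i$. By {\bf (A.2)},
\begin{equation}\label{taylor}
\begin{gathered}
(T_i-L_i)z=\dive(\hat A_i\nabla z)+\hat b_i\cdot\nabla z+\hat c_iz,\\
|\hat A_i|+|\hat b_i|=O(r^{k+\alpha}),\qquad|\hat c_i|=O(r^{k+1+\alpha})\qquad\text{in }B_R.
\end{gathered}
\end{equation}
Along a subsequence, the coefficients of $T_i$ converge in $C^\infty_{\rm loc}(\R^N)$ to those of $T_i^\infty=\dive(A_i^\infty\nabla\,\cdot)$, with $A_i^\infty$ constant and positive definite.

For large $n$ the Dirichlet problem for $T_i$ in $B_R$ is uniquely solvable, and
\begin{equation}\label{maxp}
z\in H^1_0(B_R),\ \ T_iz=\dive F+f\quad\Longrightarrow\quad\|z\|_{B_R}\leq C_R\big(\|F\|_{L^\infty}+\|f\|_{L^\infty}\big).
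\end{equation}
This is \cite[Theorem 8.16]{GT}, after absorbing the zero order term, whose coefficient is $O(r^2)$. Let $\widetilde U,\widetilde V$ solve $T_1\widetilde U=0$, $T_2\widetilde V=0$ in $B_R$ with the boundary values of $U,V$, and define
\[
\widetilde Y=r^{-s}(\widetilde V-Q\widetilde U).
\]
We have $T_1(U-\widetilde U)=(T_1-L_1)U$, and similarly for $V$. Thus \eqref{grad}, \eqref{taylor}, \eqref{maxp} and Lemma \ref{l:blowup} (i) give
\begin{equation}\label{repl}
\|U-\widetilde U\|_{B_R}=O(r^{k+\alpha}),\qquad\|V-\widetilde V\|_{B_R}=O(r^{k+\alpha})\,\|V\|_{B_{2R}}.
\end{equation}

\smallskip\noindent
{\bf Step 2: $\|Y-\widetilde Y\|_{B_R}\to0$.} On $B_{2R}$ the functions $U,Y$ are bounded and $Q=o(1)$, so $V=o(1)$. If $m=k$, then $s=k+\alpha$ and the claim follows from \eqref{repl}.

Let now $m=k+1$, so that $s=k+1+\alpha$, $A_1=A_2$ and $b_1=b_2$. Then $L_2-L_1$ and $T_2-T_1$ are multiplications by functions $g$ and $\widetilde g$ which are $O(r^2)$ on $B_{2R}$. By \eqref{taylor}, $g-\widetilde g=O(r^s)$ on $B_R$. Put
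\[
a=Q(0),\qquad W=V-aU,\qquad\widetilde W=\widetilde V-a\widetilde U.
\]
Since $\|q_n\|_{B_3}\to0$, we have $a=o(1)$ and $Q-a=o(r)$ on $B_{2R}$. As $s>1$, it follows that $W=r^sY+(Q-a)U=o(r)$ on $B_{2R}$. Moreover $L_2W=-agU=o(r^2)$, so $\|W\|_{C^1(B_R)}=o(r)$ by \eqref{grad}. Next,
\[
T_2(W-\widetilde W)=(T_2-L_2)W-a(g-\widetilde g)U-a\widetilde g(U-\widetilde U).
\]
By \eqref{taylor}, \eqref{maxp} and \eqref{repl}, $\|W-\widetilde W\|_{B_R}=o(r^s)$. The claim follows from
\[
r^s(Y-\widetilde Y)=(W-\widetilde W)-(Q-a)(U-\widetilde U)=o(r^s)+o(r)\,O(r^{k+\alpha}).
\]

\smallskip\noindent
{\bf Step 3: the limit equation.} Let $j=m+1$. We apply Lemma \ref{l:comm} to $\TT_1,\TT_2,q_n$ in the original variables. The resulting $p_\beta$ are polynomials whose degrees and coefficients are bounded independently of $n$. Rescaling and using $T_2\widetilde V=0$, we obtain
\begin{equation}\label{high}
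T_1^{\,j}T_2\widetilde Y=-\sum_{|\beta|\leq j+2}r^{2j+2-|\beta|-s}\,p_\beta(x_n+ry)\,\partial^\beta\widetilde U\qquad\text{in }B_R.
\end{equation}
Every exponent of $r$ here is at least $j-s=1-\alpha>0$. Since $\widetilde U$ is bounded and $T_1\widetilde U=0$, the functions $\widetilde U$ are bounded in $C^\infty_{\rm loc}(B_R)$. So the right hand side of \eqref{high} tends to $0$ in $C^\infty_{\rm loc}(B_R)$.

The operators $T_1^{\,j}T_2$ are uniformly elliptic of order $2j+2$, with coefficients bounded in $C^\infty(\overline{B_R})$. The functions $\widetilde Y$ are uniformly bounded by Step 2. By the interior Schauder estimates for higher order elliptic operators \cite{DN}, they are bounded in $C^\infty_{\rm loc}(B_R)$.

By Step 2 and a diagonal argument in $R$, a subsequence of $Y_n$ converges locally uniformly in $\R^N$ to a function $Y^\infty$ such that
\[
(T_1^\infty)^jT_2^\infty\,Y^\infty=0\qquad\text{in }\R^N.
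\]
By Lemma \ref{l:blowup} (i), $Y^\infty$ has polynomial growth. The symbol of $(T_1^\infty)^jT_2^\infty$ vanishes only at the origin, so the Fourier transform of $Y^\infty$ is supported in $\{0\}$. Hence $Y^\infty$ is a polynomial, which contradicts Lemma \ref{l:blowup} (ii).
\end{pfn}

\begin{pfn}{Corollary \ref{c:ratio}}
By Lemma \ref{l:doub} and connectedness, $\{u\neq0\}$ is dense in $\Omega$. After translation and scaling, Theorem \ref{t:ratio} applies near every point, with $k=0$ and any $\alpha$, and with any $k$ if the coefficients are smooth. The local quotients agree by density. If $Z(u)=Z(v)$, then also $u=\widehat wv$ with $\widehat w$ continuous. Thus $w\widehat w=1$ on a dense set, and hence everywhere.
\end{pfn}

\section{Proof of Theorem \ref{t:div}}

Lemmas \ref{l:camp} and \ref{l:blowup} use no equation for the numerator. Here Taylor's formula replaces Lemma \ref{l:comm}, once the height is bounded from below with the exact exponent.

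\begin{Lemma}\label{l:order}
Under the assumptions of Theorem \ref{t:div}, $d$ is finite, and there is $\delta>0$ such that $h(x,r)\geq\delta r^d$ for all $x\in B_1$ and $r\in(0,1]$.
\end{Lemma}

\begin{pf}
By Lemma \ref{l:doub}, {\bf (A.3)} holds, and we may assume $\|u\|_{B_1}=1$. The first bound in \eqref{height} extends to $x\in\overline{B_1}$ by continuity, so $d\leq\kappa$. The continuous function $\sum_{|\beta|\leq d}|\partial^\beta u|$ has a positive minimum on $\overline{B_1}$. By \eqref{poly}, the Taylor polynomial of $u$ of degree $d$ at $x$ has supremum norm at least $r^d/C$ on $B_r(x)$, while the remainder is at most $Cr^{d+1}$. This proves the bound for small $r$, uniformly in $x$. The remaining $r$ are covered by \eqref{height}.
\end{pf}

\begin{pfn}{Theorem \ref{t:div}}
Let $\|u\|_{B_1}=1$ and $s=m+\alpha$. By Lemma \ref{l:camp}, it suffices to bound $r^{-s}e(x,r)$ uniformly over all numerators $f$ which vanish on $Z(u)$ and satisfy $\|f\|_{C^{m+d,\alpha}(B_3)}\leq1$.

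If there is no such bound, we apply Lemma \ref{l:blowup} with $u_n=u$ and a sequence $v_n=f_n$ of such numerators. Since $\theta_n\to+\infty$ and $q_n\to0$,
\[
\varepsilon_n:=\|\theta_n^{-1}f_n-q_nu\|_{C^{m+d,\alpha}(B_3)}\to0.
\]
Let $\Pi_n$ be the Taylor polynomial of $Y_n$ of degree $m+d$ at $0$. By Lemma \ref{l:order}, for $|y|\leq1/r_n$,
\[
|Y_n(y)-\Pi_n(y)|\leq\frac{C\varepsilon_n(r_n|y|)^{s+d}}{r_n^s\,h(x_n,r_n)}\leq\frac C\delta\,\varepsilon_n|y|^{s+d}.
\]
By Lemma \ref{l:blowup} (i), the polynomials $\Pi_n$ are therefore bounded on $B_1$, and they converge along a subsequence. Then $Y_n$ converges locally uniformly to a polynomial along that subsequence, which contradicts Lemma \ref{l:blowup} (ii).
\end{pfn}

\begin{pfn}{Corollary \ref{c:div}}
In local coordinates the equation takes the form $\LL u=0$, with $\LL$ as in \eqref{op}, and $u$ is smooth. By Lemma \ref{l:doub} and connectedness, $\{u\neq0\}$ is dense in $M$. If $f$ is smooth and vanishes on $Z(u)$, Theorem \ref{t:div} gives local quotients of class $C^m$ for every $m$. They agree by density, and this proves (i).

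For (ii), by a locally finite partition of unity it suffices to treat a distribution $T$ with compact support in a coordinate ball $B_1$ as in Theorem \ref{t:div}, and to find $S$ with compact support in the same ball. Let $m$ be the order of $T$. Theorem \ref{t:div} with $f=u\varphi$ gives
\[
|\langle T,\varphi\rangle|\leq C\|\varphi\|_{C^m(B_1)}\leq C\|u\varphi\|_{C^{m+d+1}(B_1)}\qquad\text{for all }\varphi\in C^\infty_c(B_1).
\]
By the Hahn--Banach theorem, the functional $u\varphi\mapsto\langle T,\varphi\rangle$ extends to a distribution $S_0$ in $B_1$, and $uS_0=T$. We take $S=\chi S_0$, where $\chi\in C_c^\infty(B_1)$ equals $1$ near the support of $T$.
\end{pfn}

\end{document}
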